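\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\Fcal}{\mathcal F}\newcommand{\Kcal}{\mathcal K}
\newcommand{\Pcal}{\mathcal P}\newcommand{\Wcal}{\mathcal W}
\newcommand{\Ecal}{\mathcal E}\newcommand{\Lcal}{\mathcal L}
\newcommand{\fg}{\mathfrak g}\newcommand{\fp}{\mathfrak p}\newcommand{\fn}{\mathfrak n}
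\newcommand{\e}{\varepsilon}\newcommand{\w}{\omega}
\newcommand{\hgt}{\operatorname{ht}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\pr}{\operatorname{pr}}
\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\Co}{\mathrm{Co}}

\title[Khintchine's Theorem on Conformal Fractals]{Exceptional Basepoints, Projections, and Khintchine's Theorem on Conformal Fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Khintchine's theorem for every Gibbs measure of every irreducible analytic conformal iterated function system on $\R^d$, with one necessary exception: non-elementary M\"obius systems on the line whose group is virtually conjugate into $\PGL_2(\Z)$. No linearity, separation or dimension hypothesis is needed. We also show that every absolutely friendly measure satisfies Khintchine's theorem after any translation outside a set of Hausdorff dimension zero.

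Both results come from a dynamical statement which assumes no self-similarity. Expanding translates of such a measure in the space of lattices equidistribute, up to an error $\eta$, from all basepoints that are not too high in the cusp and lie outside $\eta^{-C}$ exponentially small balls.
\end{abstract}

\maketitle

\section{Introduction}

For $\psi:\N\to(0,\infty)$, let $W(\psi)$ be the set of $x\in\R^d$ for which $\max_i|qx_i-p_i|<\psi(q)$ has a solution $p\in\Z^d$ for infinitely many $q\in\N$. Call a probability measure $\mu$ on $\R^d$ a \textbf{Khintchine measure} if, for every non-increasing $\psi$,
\[
\mu(W(\psi))=\begin{cases}0&\text{if }\sum_q\psi(q)^d<\infty,\\ 1&\text{if }\sum_q\psi(q)^d=\infty.\end{cases}
\]
Lebesgue measure on a cube is the classical example. Mahler \cite{Mah} asked about approximation on the middle-thirds Cantor set, and Kleinbock, Lindenstrauss and Weiss put his problem in a general setting.

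\begin{question}[Question 10.1, \cite{KLW}]\label{q:KLW}
Is every friendly measure a Khintchine measure?
\end{question}

Khalil and Luethi \cite{KL} found the first fractal examples: self-similar measures of rational systems with the open set condition and small codimension. B\'enard, He and Zhang \cite{BHZ1,BHZ2} then proved that every irreducible self-similar measure is a Khintchine measure. Beyond linear systems the answer can be negative. The attractor of
\begin{equation}\label{eq:cf}
x\mapsto 1/(x+1),\qquad x\mapsto 1/(x+2)
\end{equation}
carries a friendly measure and consists of badly approximable numbers. We show that this failure is very rare, both among conformal fractals and among absolutely friendly measures.

\subsection{Statement of the results}
Fix an inner product on $\R^d$ and a bounded connected open set $U$. A \textbf{conformal IFS} is a finite family $\Fcal=\{f_i:i\in\Lambda\}$ of injective real analytic maps from $U$ into a compact subset of $U$, whose derivatives are similarities with $\sup\|Df_i\|<1$. It is \textbf{irreducible} if its attractor $\Kcal$ lies in no real analytic hypersurface; for $d=1$ this means that $\Kcal$ is infinite. A \textbf{Gibbs measure} of $\Fcal$ is the image on $\Kcal$ of the equilibrium state of a H\"older potential on $\Lambda^\N$. These include the self-conformal measures given by positive probability vectors. Under the open set condition, one of them is equivalent to the Hausdorff measure of $\Kcal$.

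We call $\Fcal$ \textbf{modular} if $d=1$, the $f_i$ are M\"obius maps without a common fixed point in $\R\cup\{\infty\}$, and the group they generate has a finite index subgroup which is conjugate in $\PGL_2(\R)$ to a subgroup of $\PGL_2(\Z)$.

\begin{theoremAlph}\label{thm:A}
Let $\mu$ be a Gibbs measure of an irreducible conformal IFS $\Fcal$ on $\R^d$.
\begin{enumerate}
\item If $\Fcal$ is not modular, in particular if $d\ge2$, then $\mu$ is a Khintchine measure.
\item If $\Fcal$ is modular, then some M\"obius image of $\Kcal$ consists of badly approximable numbers, so the corresponding image of $\mu$ is not a Khintchine measure.
\end{enumerate}
\end{theoremAlph}

For example, part (1) applies to the Hausdorff measure on the Julia set of $z^2-6$, and to the system \eqref{eq:cf} with $x+1$ replaced by $x+3/2$.

The next result needs no IFS. A compactly supported measure $\mu$ is \textbf{absolutely friendly} if there are $C,\alpha>0$ such that $\mu(2B)\le C\mu(B)$ and $\mu\{x\in B:\dist(x,\Lcal)\le\e r\}\le C\e^\alpha\mu(B)$ for all balls $B$ of radius $r\le1$ centred on its support, all affine hyperplanes $\Lcal$ and all $\e>0$. Such measures, and the measures of Theorem~\ref{thm:A}, are \textbf{diffuse} in the sense of Definition~\ref{def:diffuse}.

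\begin{theoremAlph}\label{thm:B}
Let $\mu$ be a diffuse, for instance absolutely friendly, probability measure on $\R^d$. The set of $y\in\R^d$ for which the translate of $\mu$ by $y$ is not a Khintchine measure has Hausdorff dimension zero. In fact, for some $C=C(\mu)$, it has zero Hausdorff measure for the gauge $(\log 1/r)^{-C}$.
\end{theoremAlph}

Thus $\mu*\nu$ is a Khintchine measure for every probability measure $\nu$ that vanishes on sets of dimension zero. The gauge is optimal up to the value of $C$; see Remark~\ref{rem:sharp}.

We turn to dynamics. Let $G$ be the group of real $(d+1)\times(d+1)$ matrices of determinant $\pm1$, let $\Gamma=\mathrm{GL}_{d+1}(\Z)$, and let $X=G/\Gamma$ be the space of unimodular lattices, with $x_0=\Z^{d+1}$ and Haar probability measure $m_X$. We give $X$ the metric induced by a right invariant Riemannian metric, and write $\hgt(x)$ for the reciprocal of the length of a shortest nonzero vector of $x$. Put
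\[
a_t=e^{-\frac{dt}{d+1}}\begin{pmatrix}e^tI_d&0\\0&1\end{pmatrix},\qquad u(s)=\begin{pmatrix}I_d&-s\\0&1\end{pmatrix}.
\]
Let $\Wcal(\nu,\nu')$ be the supremum of $|\nu(f)-\nu'(f)|$ over $1$-Lipschitz $f:X\to[-1,1]$, and set
\[
\Phi_t(x)=\Wcal\Big(\int\delta_{a_tu(s)x}\,d\mu(s),\,m_X\Big),\qquad t\in\N,\ x\in X .
\]

\begin{theoremAlph}\label{thm:C}
For every $\Theta$ there is $C=C(d,\Theta)$ such that, for every $\Theta$-diffuse $\mu$, every $t\ge C$ and every $\eta\in[e^{-t/C},1/2]$, the set
\[
\{x\in X:\ \hgt(x)\le e^{t/(2d+2)},\ \Phi_t(x)>\eta\}
\]
can be covered by $\eta^{-C}$ balls of radius $e^{-t/2}$.
\end{theoremAlph}

For \eqref{eq:cf} the lattice $x_0$ is one of the exceptional basepoints. For non-modular systems it is not.

\begin{theoremAlph}\label{thm:D}
In the setting of Theorem~\ref{thm:A}(1) there is $\kappa>0$ such that $\Phi_t(x_0)\ll\exp(-t^\kappa)$. Unless $\Fcal$ consists of M\"obius maps of the line without a common fixed point, $\Phi_t(x_0)\ll e^{-\kappa t}$.
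\end{theoremAlph}

\subsection{Limitations}
We do not treat friendly measures that are not absolutely friendly, such as fractal measures on curves. We also do not decide exactly which conjugates of a modular system give Khintchine measures. The papers \cite{BHZ1,BHZ2} allow infinite self-similar systems that contract only on average, and they count solutions asymptotically; we do not recover those two refinements.

\subsection{Related work}
Extremality of fractal measures was proved in \cite{Wei,KLW}, and in \cite{Urb} for self-conformal measures. The case $\psi(q)=\e q^{-1/d}$ on self-similar sets was settled in \cite{EFS,SW}. Since \cite{BHZ2}, the dichotomy has been extended by Shao \cite{Shao} to $C^{1+\alpha}$ images of self-similar measures. Aggarwal--Gorodnik \cite{AG} and Zhang \cite{Zha} treated products of self-similar measures, with weights. All these extensions start from self-similar measures, whereas a general conformal IFS is not smoothly conjugate to a linear one. (Shao also mentions work of Li, Pan, Tong and Xu, which we have not seen.) The random walks attached to non-elementary M\"obius systems with algebraic coefficients and Bernoulli weights are covered by the effective equidistribution theorem of B\'enard and He \cite{BH2}. We need no algebraicity.

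Our proof of Theorem~\ref{thm:C} follows the scheme of \cite{BFLM,BH1,BHZ1}: obtain some dimension, increase it by a projection theorem, and finish with a spectral gap. Multislicing is due to \cite{BH1}. The estimates of Proposition~\ref{prop:proj} adapt ideas from \cite{BHZ2,BH2}, notably the use of one of two complementary projections, followed by interpolation between scales. The new point is that the increments need no stationarity, provided that many basepoints are driven by the same increments.

\subsection{Outline of the proof}
Suppose that $N$ separated basepoints are all exceptional, and move them together by $a_tu(s)$. They repel each other (Section~\ref{sec:prelim}), so the moving cloud has positive dimension at scales above $1/N$. Its information profile is a supersolution of a discrete heat equation, with a strict gain until the dimension is nearly full. This proves Theorem~\ref{thm:C} in Section~\ref{sec:equi}. In Section~\ref{sec:dani} we derive Khintchine's theorem from conditional equidistribution and prove Theorem~\ref{thm:B}.

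For a conformal IFS, the maps $f_\w$ given by words of length $m$ supply the cloud, since they are nearly affine at small scales. Section~\ref{sec:conf} shows that the cloud is spread out unless $f_\w$ and $\gamma\circ f_{\w'}$ often nearly coincide for some $\gamma\in\Gamma$. Section~\ref{sec:coin} excludes this using conformality when $d\ge2$ and the Schwarzian derivative when $d=1$. M\"obius systems require an arithmetic argument, given in Appendix~\ref{sec:mob}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
The positive constants $\kappa$ and $C$ may decrease, respectively increase, from line to line. They and the implied constants depend only on $d$ and $\Theta$, and from Section~\ref{sec:conf} onwards on $\Fcal$ and $\mu$. We identify $z\in\R^d$ with the line through $\hat z=(z,1)$. Then $G$ acts by projective maps, $a_t$ as $z\mapsto e^tz$ and $u(s)$ as $z\mapsto z-s$. A lattice $x$ has a basis of vectors of length $O(\hgt(x)^d)$, so
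\begin{equation}\label{eq:inj}
gx=x,\ g\ne I\quad\Longrightarrow\quad\|g-I\|\gg\hgt(x)^{-(d+1)}.
\end{equation}

\subsection{Diffuse measures}
\begin{definition}\label{def:diffuse}
A random vector $s\in\R^d$ with $|s|\le\Theta$, or its law, is \textbf{$\Theta$-diffuse} if the probability space $\Omega$ carries nested finite partitions $\Pcal_0=\{\Omega\},\Pcal_1,\dots$ such that, for each cell $Q\in\Pcal_n$:
\begin{enumerate}
\item[(D1)] $s(Q)$ has diameter at most $\Theta e^{-n}$;
\item[(D2)] $\PP(Q')\ge\PP(Q)/\Theta$ for each $Q'\in\Pcal_{n+1}$ inside $Q$;
\item[(D3)] $s(Q)$ is not contained in the $e^{-n}/\Theta$-neighbourhood of any affine hyperplane.
\end{enumerate}
It is \textbf{diffuse} if it is $\Theta$-diffuse for some $\Theta$.
\end{definition}

We may take $\Omega$ to be the space of ends of the tree of cells. This is a compact ultrametric space whose balls are the cells, $\PP$ is doubling on it, and $s$ is continuous. Mark a point $s_Q\in s(Q)$ in each cell. Conditionally on $Q\in\Pcal_n$, the vector $e^n(s-s_Q)$ is again $\Theta$-diffuse. A bounded tuple of independent diffuse vectors is diffuse for the product partitions. An absolutely friendly measure is diffuse: use Christ's cubes \cite{Chr}, which at level $n$ have diameter $O(e^{-n})$ and contain a ball of the support of radius $\gg e^{-n}$.

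In the rest of this section $s$ is $\Theta$-diffuse.

\begin{lem}\label{lem:decay}
Let $\e>0$.
\begin{enumerate}
\item $\PP(\dist(s,\Lcal)\le\e)\ll\e^\kappa$ for each affine hyperplane $\Lcal$.
\item If $F$ has $C^2$-norm at most $1$ on the $1/\Theta$-neighbourhood of $s(\Omega)$, then
$\PP(|F(s)|\le\e,\ |\nabla F(s)|\ge\e^{1/4})\ll\e^\kappa$.
\item If $P$ is a polynomial map of bounded degree whose largest coefficient has modulus $1$, then $\PP(|P(s)|\le\e)\ll\e^\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Choose $R$ with $\Theta e^{-R}<1/(2\Theta)$. If $\e<e^{-n}/(2\Theta)$, each cell of $\Pcal_n$ contains a cell of $\Pcal_{n+R}$ on which $\dist(s,\Lcal)>\e$. Its conditional probability is at least $\Theta^{-R}$. Iterate over $n=0,R,2R,\dots$.

(2) Condition on a cell $Q\in\Pcal_n$ that meets the event, where $e^{-n}\asymp\e^{1/2}$. On $Q$ the function $F$ is affine up to $O(\e)$, with slope at least $\e^{1/4}$. The event therefore puts $e^n(s-s_Q)$ within $O(\e^{1/4})$ of a hyperplane, and (1) applies.

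(3) We may assume $P$ is scalar, and we induct on the degree. If all non-constant coefficients are small, then $|P(s)|\ge1/2$. Otherwise some $\partial_iP$ has a coefficient $\gg1$. Apply the inductive hypothesis to $\partial_iP$ and (2) to a multiple of $P$.
\end{proof}

Consequently $\sup|P(s)|$ is comparable to the largest coefficient of $P$. After rescaling, every cell $Q$ satisfies
\begin{equation}\label{eq:good}
\PP\big(|P(s)|\le\e\sup\nolimits_Q|P(s)|\ \big|\ Q\big)\ll\e^\kappa\qquad(P\ne0).
\end{equation}

\subsection{Non-divergence and separation}
\begin{lem}\label{lem:nd}
If $\hgt(x)\le e^{t/(d+1)}$, then $\PP(\hgt(a_tu(s)x)>H)\ll H^{-\kappa}$ for all $H\ge1$.
\end{lem}
\begin{proof}
We use the Kleinbock--Margulis non-divergence theorem, in the form proved in \cite{KT} for doubling measures on Besicovitch metric spaces, such as $\Omega$. It gives the conclusion provided that, for each nonzero subgroup of $x$, the covolume of its image under $a_tu(s)$ satisfies \eqref{eq:good} and has supremum $\gg1$.

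For rank $k\le d$ this covolume is the norm of the polynomial $a_tu(s)w$, where $w\in\bigwedge^kx$ and $|w|\gg\hgt(x)^{-k}$. Write $w=w_1+w_2\wedge e_{d+1}$ with $w_1,w_2\in\bigwedge\R^d$. The component of $a_tu(s)w$ in $\bigwedge^k\R^d$ is $e^{kt/(d+1)}(w_1-w_2\wedge s)$. Its supremum is $\gg e^{kt/(d+1)}|w|\gg1$. In rank $d+1$ the covolume is constant and at least $1$.
\end{proof}

The next lemma is a form of the linearization technique of Dani and Margulis \cite{DM}.

\begin{lem}\label{lem:sep}
Let $x,x'\in X$ with $\hgt(x)\le e^{t/(d+1)}$, and let $\rho>0$. For $g\in G$ put $M_g=a_tu(s)g\,u(-s)a_{-t}$. Outside an event of probability $O(\rho^\kappa)$, every $g$ with $gx=x'$ and $\|M_g-I\|\le\rho$ satisfies $\|g-I\|\le e^{-t}$.
\end{lem}
\begin{proof}
We may assume $\rho$ is small. The upper right block of $M_g$ is $e^t$ times a polynomial in $s$ which depends linearly on $g$ and vanishes only for scalar $g$. So if $\|M_g-I\|\le\rho^{1/2}$ on all of $\Omega$, then $g$ is within $O(\rho^{1/2}e^{-t})$ of a scalar. Since $|\det g|=1$ and $\tr g=\tr M_g>0$, we then have $\|g-I\|\le e^{-t}$.

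By Lemma~\ref{lem:nd} we may discard the event $\hgt(a_tu(s)x)>\rho^{-1/(4d+4)}$. Take a remaining point of $\Omega$ at which the conclusion fails for some $g$. Let $Q$ be the cell of least level that contains this point and on which $\|M_g-I\|\le\rho^{1/2}$. We have just seen that its level is positive.

Distinct pairs $(g,Q)$ obtained in this way have disjoint cells. Indeed, suppose $Q\subseteq Q'$. At the point that produced $(g,Q)$, the matrix $M_g^{-1}M_{g'}=I+O(\rho^{1/2})$ fixes $a_tu(s)x$. So $g=g'$ by \eqref{eq:inj}, and then $Q=Q'$. Finally, \eqref{eq:good} on the parent of $Q$ and (D2) give $\PP(Q\cap\{\|M_g-I\|\le\rho\})\ll\rho^\kappa\PP(Q)$. Sum over the pairs.
\end{proof}

\begin{lem}\label{lem:haar}
The function $\Phi_t$ is $O(e^t)$-Lipschitz, and $\int\Phi_t\,dm_X\ll e^{-\kappa t}$.
\end{lem}
\begin{proof}
The first claim holds because $\|\mathrm{Ad}(a_tu(s))\|\ll e^t$. Let $\varphi$ be smooth with mean zero, and let $s'$ be an independent copy of $s$. Decay of matrix coefficients \cite[\S3]{KM} and Lemma~\ref{lem:decay}(1) give, for a fixed Sobolev norm $\mathcal S$,
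\[
\int|\EE\,\varphi(a_tu(s)x)|^2\,dm_X(x)=\EE\,\langle\varphi\circ u(e^t(s-s')),\varphi\rangle\ll\mathcal S(\varphi)^2e^{-\kappa t}.
\]
Take a smooth partition of unity $(\varphi_j)$ over $\{\hgt\le1/\e\}$, with $O(\e^{-C})$ members, each supported in an $\e$-ball and with $\mathcal S(\varphi_j)\ll\e^{-C}$. For every probability measure $\nu$ we have $\Wcal(\nu,m_X)\ll\e+\sum_j|\nu(\varphi_j)-m_X(\varphi_j)|$. Hence $\int\Phi_t\,dm_X\ll\e+\e^{-C}e^{-\kappa t}$, and we optimize in $\e$.
\end{proof}

\section{Equidistribution from Almost Every Basepoint}\label{sec:equi}

This section proves Theorem~\ref{thm:C}. We will use it in the following form.

\begin{corollary}\label{cor:C}
If $\mu$ is $\Theta$-diffuse and $\nu$ is a measure on $X$ of mass at most $1$, then
\[
\int\Phi_t\,d\nu\ll\big(e^{-t}+\nu\otimes\nu\{\dist\le2e^{-t/2}\}\big)^\kappa+\nu\{\hgt>e^{t/(2d+2)}\}.
\]
\end{corollary}
\begin{proof}
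Let $\zeta$ be the quantity in parentheses, which we may assume is small. Balls of radius $e^{-t/2}$ have mass at most $\zeta^{1/2}$. Apply Theorem~\ref{thm:C} with $\eta=\zeta^{1/(4C)}$.
\end{proof}

\subsection{Information functions}
Let $A,B,B'$ be discrete functions of a random variable $Y$. The \textbf{information} $\iota(A)$ is the random variable equal to $-\log\PP(A=a)$ where $A=a$. We put $\iota(A|B)=\iota(A,B)-\iota(B)\ge0$. Random data independent of $Y$ are held fixed when $\iota$ is computed. For $h\ge0$ we have two basic estimates.
\begin{enumerate}
\item[(I1)] If, on an event $E$, each value of $B$ leaves at most $K$ possibilities for $A$, then $\PP(E\cap\{\iota(A|B)>\log K+h\})\le e^{-h}$.
\item[(I2)] $\PP\big(\iota(A|B,B')>\iota(A|B)+h\big)\le e^{-h}$.
\end{enumerate}
The first is a union bound. The second is Markov's inequality, since $\exp(\iota(A|B,B')-\iota(A|B))$ has mean at most $1$.

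We work along a sequence of configurations with a parameter $L\to\infty$. An event is \textbf{negligible} if its probability is $O(e^{-cL})$ for some $c>0$. We write $F\preceq F'$ if $\{F>F'+\e L\}$ is negligible for every $\e>0$, and $F\approx F'$ if this holds in both directions. We say that $B$ \textbf{determines} $A$ if, for every $\e>0$ and off a negligible event, $B$ leaves at most $e^{\e L}$ possibilities for $A$. In that case $\iota(A|B)\approx0$. By (I1) and (I2), the usual manipulations of entropy are valid for $\iota$, with $\preceq$ in place of $\le$.

If $z_1,\dots,z_r$ are independent copies of $z$, jointly independent of $w$, then Jensen's inequality gives
\begin{equation}\label{eq:sym}
\PP\big((w,z)\in E\big)^r\le\PP\big((w,z_i)\in E\text{ for all }i\big).
\end{equation}
In particular, $\sum_iF(w,z_i)\preceq0$ implies $F(w,z)\preceq0$.

\subsection{Two families of projections}
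Let $\fg=\mathfrak{sl}_{d+1}(\R)$, $D=\dim\fg=d(d+2)$ and $\theta=1/(d+2)$. For $z\in\R^d$ put
\[
\fp_z=\{w\in\fg:w\hat z\in\R\hat z\},\qquad\fn_z=\{\hat z\otimes\xi:\ \xi\in(\R^{d+1})^*,\ \xi(\hat z)=0\}.
\]
Let $[w]_r$ be the dyadic cube of side in $[e^{-r},2e^{-r})$ that contains $w$. Let $v$ be a uniformly bounded random vector in $\fg$, let $z$ be an independent $\Theta$-diffuse vector, and let $l\asymp L$. For a subspace $V$ put $J(V)=\iota([\pr_{V^\perp}v]_l)$, and write $J=J(0)$.

\begin{prop}\label{prop:proj}
The following hold uniformly in the laws of $v$ and $z$.
\begin{enumerate}
\item $J(\fp_z)\succeq\theta J$ and $J(\fn_z)\succeq(1-\theta)J$.
\item For each $\beta>0$ there is $\e_0\in(0,\beta)$ such that it is negligible to have both $J(\fp_z)+J(\fn_z)\le J+\e_0l$ and
\begin{equation}\label{eq:E}
J\le(D-\beta)l,\qquad\iota([v]_r)\ge\beta r-\e_0l\quad\text{for all }0\le r\le l.
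\end{equation}
\end{enumerate}
\end{prop}

The gain in (2) comes from He's extension of Bourgain's projection theorem \cite{Bou}. Write $N_\delta$ for the $\delta$-covering number.

\begin{theorem}[Theorem 1, \cite{He}]\label{thm:he}
Given $\beta,\kappa>0$, there is $\e>0$ such that the following holds for small $\delta$. Let $A$ lie in the unit ball of $\R^D$, with $\delta^{-\beta}\le N_\delta(A)\le\delta^{\beta-D}$, and let $\ell$ be a random unit vector. Suppose that for all $\rho\ge\delta$, all balls $B_\rho$ of radius $\rho$ and all unit vectors $w$,
\[
N_\delta(A\cap B_\rho)\le\delta^{-\e}\rho^\kappa N_\delta(A),\qquad\PP(|\langle\ell,w\rangle|\le\rho)\le\delta^{-\e}\rho^\kappa .
\]
Then, with probability at least $1-\delta^\e$, every $A'\subseteq A$ with $N_\delta(A')\ge\delta^\e N_\delta(A)$ satisfies $N_\delta(\pr_{\ell^\perp}A')\ge\delta^{-\e}N_\delta(A)^{1-1/D}$.
\end{theorem}
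In \cite{He} the exponent of $N_\delta(A)$ is fixed in advance. The form above follows by compactness.

\begin{proof}[Proof of Proposition~\ref{prop:proj}]
\textbf{Step 1: Submodularity.} Take independent copies $z_0,\dots,z_{d+1}$ of $z$, and write $\fp_i,\fn_i$ for their subspaces. Fix $\e>0$. By Lemma~\ref{lem:decay}(3), off a negligible event any $d+1$ of the $\hat z_i$ have determinant at least $e^{-\e L}$ in modulus. A matrix of condition number $e^{O(\e L)}$ then carries their lines to the standard frame $e_1,\dots,e_{d+1},\sum e_j$. So if $V,V'$ are built from the $\fp_i,\fn_i$ by fixed sums and intersections, then
\[
\dist(w,V\cap V')\le e^{O(\e L)}\big(\dist(w,V)+\dist(w,V')\big).
\]
Hence the cubes defining $J(V)$ and $J(V')$ together determine the one defining $J(V\cap V')$, and each determines the one defining $J(V+V')$. By (I1) and (I2),
\begin{equation}\label{eq:submod}
J(V\cap V')+J(V+V')\preceq J(V)+J(V').
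\end{equation}

\textbf{Step 2: Proof of (1).} We have
\[
\bigcap_{i=0}^{d+1}\fp_i=0,\qquad\fg=\bigoplus_{i=0}^{d+1}\fn_i,\qquad\fg/\fp_0=\bigoplus_{i=1}^d(\fp_0+\fn_i)/\fp_0 .
\]
For the first, a matrix having all frame vectors as eigenvectors is scalar. For the second, in the standard frame the first $d+1$ summands give the off-diagonal matrices, and the last one supplies every traceless diagonal. For the third, $w\mapsto w\hat z_0$ identifies $\fg/\fp_0$ with $\R^{d+1}/\R\hat z_0$ and sends $\fn_i$ onto the line of $\hat z_i$. Repeated use of \eqref{eq:submod} now gives
\[
J\preceq\sum_iJ(\fp_i),\qquad\sum_i\big(J-J(\fn_i)\big)\preceq J,\qquad\sum_{i=1}^d\big(J(\fp_0)-J(\fp_0+\fn_i)\big)\preceq J(\fp_0).
\]
By \eqref{eq:sym} we obtain (1), and also $J(\fp_j)-J(\fp_j+\fn_0)\preceq J(\fp_j)/d$ for $j\ne0$.

\textbf{Step 3: Reduction to a line.} Put $V_0=\fn_0$ and $V_j=V_{j-1}\cap\fp_j$. By \eqref{eq:submod} and $V_{j-1}\subseteq\fn_0$, we have $J(V_j)-J(V_{j-1})\preceq J(\fp_j)-J(\fp_j+\fn_0)$. So $\ell=V_{d-1}$ satisfies
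\[
J(\ell)\preceq J(\fn_0)+\frac1d\sum_{j=1}^{d-1}J(\fp_j).
\]
Suppose the event in (2) holds for each of $z_0,\dots,z_{d-1}$. By (1), off a negligible event, $J(\fn_0)\le(1-\theta)J+2\e_0l$ and $J(\fp_j)\le\theta J+2\e_0l$. Since $\theta/d=1/D$, this gives
\begin{equation}\label{eq:line}
J(\ell)\le(1-1/D)J+5\e_0l .
\end{equation}
By \eqref{eq:sym}, it suffices to show that \eqref{eq:E} and \eqref{eq:line} together are negligible.

\textbf{Step 4: The gain.} The space $\ell$ is the line spanned by $\hat z_0\otimes\det(\hat z_0,\dots,\hat z_{d-1},\cdot)$. This is a polynomial in the $z_j$ whose values span $\fg$, because rank one nilpotent matrices do. By Lemma~\ref{lem:decay}(3), $\ell$ satisfies the hypothesis of Theorem~\ref{thm:he}.

Let $\delta=e^{-l}$. Let $A_j$ be the union of the cubes $[v]_l$ on which \eqref{eq:E} holds and $j\le J<j+1$. There are $O(l)$ such sets, so we may discard those of probability less than $\delta^{\e_0}$. Each cube of $A_j$ has mass $\asymp e^{-j}$, so the remaining sets satisfy
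\[
\delta^{\e_0}e^j\ll N_\delta(A_j)\ll e^j,\qquad N_\delta(A_j\cap B_\rho)\ll\delta^{-2\e_0}\rho^\beta N_\delta(A_j)\quad(\rho\ge\delta).
\]
For small $\e_0$, Theorem~\ref{thm:he} applies to a fixed rescaling of $A_j$, with $\e$ independent of $\e_0$. Given $\ell$, let $A'$ be the set of values of $v$ in $A_j$ at which \eqref{eq:line} holds. Each cube meeting $\pr_{\ell^\perp}A'$ has mass $\gg\delta^{5\e_0}e^{-(1-1/D)j}$. Hence $N_\delta(\pr_{\ell^\perp}A')\ll\delta^{-6\e_0}N_\delta(A_j)^{1-1/D}$. If $6\e_0<\e$, then outside a set of $\ell$ of probability $\delta^\e$ we get $N_\delta(A')<\delta^\e N_\delta(A_j)$, and so $\PP(v\in A')\ll\delta^\e$.
\end{proof}

\subsection{Set up}
Suppose that Theorem~\ref{thm:C} fails for $C=n$, for every $n$. The corresponding set contains $N=\lceil\eta^{-\sqrt n}\rceil$ points that are $e^{-t/2}$-separated. Put $L=\log N$. Then $L\to\infty$, $L=o(t)$ and $\eta\ge e^{-o(L)}$. Let $Y$ be uniform on these points and independent of the $\Theta$-diffuse vector $s$. We reach a contradiction by proving
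\begin{equation}\label{eq:goal}
\EE\,\Phi_t(Y)\ll e^{-cL}\quad\text{for some }c>0 .
\end{equation}

From now on $\tau$ and $l$ are integers, $0\le t-\tau\ll L$, and $k,l\asymp L$. Let $Q$ be the random cell of $\Pcal_\tau$, and put
\[
y_\tau=a_\tau u(s_Q)Y,\qquad z=e^\tau(s-s_Q).
\]
Then $y_{\tau+l}=u(O(1))a_lu(z)y_\tau$, where the factor $u(O(1))$ does not depend on $Y$. By Lemma~\ref{lem:nd} and \eqref{eq:inj}, the injectivity radius at $y_\tau$ exceeds $e^{-\e L}$ off a negligible event, for each $\e>0$. We use this freely.

Let $R_k(y)$ be the Voronoi cell of $y$ for a maximal $e^{-k}$-separated subset of $X$. A ball of radius $O(e^{-k})$ meets $O(1)$ such cells. Write $y=\exp(e^{-k}v_k(y))y^*$, where $y^*$ is the centre of $R_k(y)$ and $v_k(y)\in\fg$ is bounded. If $y$ and $y'=\exp(w)y$ lie in the same cell, and $|w|$ and $e^{-k}$ are much smaller than the injectivity radius, then
\begin{equation}\label{eq:bch}
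v_k(y')-v_k(y)=e^kw+O(e^{-k}).
\end{equation}
With $s$ held fixed, define
\[
h(\tau,k)=\iota(R_k(y_\tau)),\qquad J_k(V)=\iota\big([\pr_{V^\perp}v_k(y_\tau)]_l\ \big|\ R_k(y_\tau)\big).
\]
By \eqref{eq:bch}, for $0\le r\le k$,
\begin{equation}\label{eq:incr}
\iota\big([v_k(y_\tau)]_r\ \big|\ R_k(y_\tau)\big)\approx h(\tau,k+r)-h(\tau,k).
\end{equation}
Given $Q$ and $R_k(y_\tau)$, the vectors $v_k(y_\tau)$ and $z$ are independent and $z$ is $\Theta$-diffuse. So Proposition~\ref{prop:proj} applies to $J_k$.

\begin{lem}\label{lem:slice}
If $l\le k/2$, then $h(\tau+l,k)\succeq h(\tau,k-l)+J_{k-l}(\fn_z)+J_k(\fp_z)$.
\end{lem}
\begin{proof}
Put $A=R_k(y_{\tau+l})$, $R=R_k(y_\tau)$, and
\[
B=\big(R_{k-l}(y_\tau),[\pr_{\fn_z^\perp}v_{k-l}(y_\tau)]_l\big),\qquad B'=[\pr_{\fp_z^\perp}v_k(y_\tau)]_l .
\]
If two values $y,y'$ of $y_\tau$ give the same $A$, then $y'=\exp(w)y$ with $|\mathrm{Ad}(a_lu(z))w|\ll e^{-k}$. The map $\mathrm{Ad}(u(z))$ sends $\fn_z$ to the lower left block and $\fp_z$ to the block lower triangular algebra. Therefore
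\[
|w|\ll e^{l-k},\qquad\dist(w,\fn_z)\ll e^{-k},\qquad\dist(w,\fp_z)\ll e^{-k-l}.
\]
By \eqref{eq:bch}, $A$ determines $B$ and $(A,R)$ determines $B'$. Also $R$ determines $B$. Hence
\[
\iota(A)\succeq\iota(B)+\iota(A|B)\succeq\iota(B)+\iota(A|B,R)\succeq\iota(B)+\iota(A|R)\succeq\iota(B)+\iota(B'|R).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
Let $\mathsf P(\alpha)$ be the following statement: there is $b>0$ such that $h(\tau,k)\succeq\alpha k$ for all sequences $\tau,k$ as above with $k\le bL$.

\textbf{Step 1: Initial dimension.} The mean of $e^{-h(\tau,k)}$ is the probability that two independent copies of $Y$, moved by the same $s$, land in the same cell. Distinct values of $Y$ are $e^{-t/2}$-separated and $\tau=t-o(t)$. So by Lemma~\ref{lem:sep} this probability is at most $1/N+O(e^{-\kappa k})$. Markov's inequality gives $\mathsf P(\alpha_0)$ for some $\alpha_0=\alpha_0(d,\Theta)>0$.

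\textbf{Step 2: Increasing the dimension.} Fix a small $\e>0$. Put $\beta=\min(\alpha_0,\e/2)$ and take $\e_0$ from Proposition~\ref{prop:proj}. Assume $\mathsf P(\alpha)$ with $\alpha_0\le\alpha\le D-\e$, and let $k\le bL/2$ and $l=\lfloor k/2\rfloor$. The following quantities are $\succeq0$ at all the times and scales used below:
\[
\Delta(\tau,j)=h(\tau,j)-\alpha j,\qquad G^\fp_j=J_j(\fp_z)-\theta J_j(0),\qquad G^\fn_j=J_j(\fn_z)-(1-\theta)J_j(0).
\]
For $j\in\{k,k+l\}$, Lemma~\ref{lem:slice} and \eqref{eq:incr} give
\begin{equation}\label{eq:heat}
\Delta(\tau+l,j)\succeq\theta\Delta(\tau,j-l)+(1-2\theta)\Delta(\tau,j)+\theta\Delta(\tau,j+l)+G^\fn_{j-l}+G^\fp_j .
\end{equation}
Put $S(\tau)=\Delta(\tau,k)+\Delta(\tau,k+l)$. Since $1-2\theta\ge\theta$, adding the two inequalities yields
\[
S(\tau+l)\succeq\theta S(\tau)+\big(J_k(\fp_z)+J_k(\fn_z)-J_k(0)\big),
\]
and both terms on the right are $\succeq0$.

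Suppose $S(\tau)\le\e_0l/4$. Off a negligible event, \eqref{eq:incr} and $\mathsf P(\alpha)$ then give $J_k(0)\le(\alpha+\e_0/2)l$. They also give $\iota([v_k]_r\,|\,R_k)\ge\alpha r-\e_0l/2$ for the finitely many multiples $r\le l$ of $\e_0l/(2D)$. As the left side is non-decreasing in $r$, condition \eqref{eq:E} holds. By Proposition~\ref{prop:proj}(2), the second term is then at least $\e_0l$ off a negligible event.

In either case $S(\tau+l)\succeq\theta\e_0l/4$. One more application of \eqref{eq:heat} gives
\[
\Delta(\tau+2l,k)\succeq\theta S(\tau+l)\succeq\theta^2\e_0l/4 .
\]
Thus $\mathsf P(\alpha+\theta^2\e_0/8)$ holds. After finitely many steps we obtain $\mathsf P(D-\e)$.

\textbf{Step 3: Spectral gap.} Take $k=bL$ with $b$ as in $\mathsf P(D-\e)$, and let $l=\lfloor k/2\rfloor$ and $\tau=t-l$. Write $\Phi^Q_l$ for the function $\Phi_l$ attached to the law of $z$ given $Q$. By convexity, $\EE\,\Phi_t(Y)\le\EE\,\Phi^Q_l(y_\tau)$.

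Off a negligible event, the cell $R_k(y_\tau)$ has probability at most $e^{-(D-2\e)k}$ given $Q$, and it has Haar measure $\gg e^{-Dk}$. By Lemma~\ref{lem:haar}, these cells contribute
\[
\ll e^{l-k}+e^{2\e k}\sup_Q\int\Phi_l^Q\,dm_X\ll e^{-k/2}+e^{2\e k-\kappa k/2}.
\]
Here $\kappa$ does not depend on $\e$. Choosing $\e<\kappa/8$ proves \eqref{eq:goal}.\qed

\section{From Dynamics to Khintchine's Theorem}\label{sec:dani}

Here we give a criterion for a diffuse measure to be a Khintchine measure, and deduce Theorem~\ref{thm:B}. For a diffuse vector $s$ put $x_t=a_tu(s)x_0$ and
\[
\Ecal(t,l)=\EE\,\Wcal\big(\text{law of $x_t$ given }\Pcal_{t-l},\ m_X\big).
\]
By convexity, $\Ecal(t,l)$ is non-increasing in $l$ and $\Phi_t(x_0)\le\Ecal(t,l)$.

\begin{prop}\label{prop:crit}
If $\Ecal(t,\lceil K\log t\rceil)=O(t^{-3})$ for some $K$, then the law of $s$ is a Khintchine measure.
\end{prop}
\begin{proof}
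We use three facts from \cite{KM}.
\begin{itemize}
\item (\S7) $m_X(\hgt\ge H)\ll H^{-(d+1)}$.
\item (Theorem 1.7) If $\sum_tH_t^{-(d+1)}=\infty$, then for $m_X$-almost every $x$ we have $\hgt(a_tx)\ge H_t$ infinitely often.
\item (\S8) Given $\psi$, there is a sequence $H_t>0$ such that $\sum_tH_t^{-(d+1)}$ converges exactly when $\sum_q\psi(q)^d$ does, and
\[
\hgt(x_t)\ge CH_t\text{ infinitely often}\ \Rightarrow\ s\in W(\psi)\ \Rightarrow\ \hgt(x_t)\ge H_t/C\text{ infinitely often}.
\]
\end{itemize}
Since $\log\hgt$ is Lipschitz, $\PP(\hgt(x_t)\ge H_t/C)\ll H_t^{-(d+1)}+O(t^{-3})$. The convergence case follows from the Borel--Cantelli lemma.

Assume the series diverges. Let $t_0=3$ and $t_j=t_{j-1}+\lceil\log t_{j-1}\rceil$. Let $\chi(r)=\max(0,\min(r,1))$. For a large constant $C'$ put
\[
\varphi_j(x)=\max_{t_{j-1}<t\le t_j}\chi\Big(\log\frac{\hgt(a_{t-t_j}x)}{C'H_t}\Big).
\]
This function is $O(t_j)$-Lipschitz. By the second fact, $\varphi_j(a_{t_j}x)=1$ infinitely often for almost every $x$, so $\sum_jm_X(\varphi_j)=\infty$. Choose an integer $M$ with $t_j-t_{j-M}\ge\lceil K\log t_j\rceil$ for large $j$. Restrict $j$ to a residue class modulo $M$ on which the series still diverges.

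Let $A_j$ be the union of the cells of $\Pcal_{t_j}$ on which $\varphi_j(x_{t_j})$ is not identically zero. On such a cell $x_t$ varies only by $u(O(1))$ for $t\le t_j$. So on $A_j$ we have $\hgt(x_t)\ge CH_t$ for some $t\in(t_{j-1},t_j]$, provided $C'$ is large. Moreover,
\[
\PP(A_j\mid\Pcal_{t_{j-M}})\ge m_X(\varphi_j)-Z_j,\qquad Z_j\ge0,\quad\EE Z_j=O(t_j^{-2}).
\]
The sum of these conditional probabilities therefore diverges almost surely. By L\'evy's conditional Borel--Cantelli lemma, almost surely infinitely many $A_j$ occur.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
It suffices to consider $y$ in a cube of side $1/2$. Write $\Ecal_y$ for the quantity $\Ecal$ attached to $s+y$. With $\tau=t-l$ and $Q\in\Pcal_\tau$ as before,
\[
\Ecal_y(t,l)=\EE\,\Phi_l^Q\big(a_\tau u(s_Q)u(y)x_0\big).
\]
Let $l=\lceil K\log t\rceil$ and $N=\lceil t^K\rceil$, with $t$ large, and let $y_1,\dots,y_N$ be $e^{-t/2}$-separated. No $g$ with $\|g-I\|\le e^{-\tau}$ sends $u(y_i)x_0$ to $u(y_j)x_0$ for $i\ne j$, since $u(y_i-y_j)$ would then be within $O(e^{-\tau})$ of an integer matrix.

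Apply Corollary~\ref{cor:C} to the uniform measure on the points $a_\tau u(s_Q)u(y_i)x_0$, and average over $Q$. Lemmas~\ref{lem:nd} and~\ref{lem:sep} and Jensen's inequality give
\[
\frac1N\sum_i\Ecal_{y_i}(t,l)\ll(e^{-l}+1/N)^\kappa\ll t^{-4}\qquad\text{for }K=4/\kappa .
\]
So for large $t$ the set $\{y:\Ecal_y(t,l)>t^{-3}\}$ is covered by $N$ balls of radius $e^{-t/2}$. By Proposition~\ref{prop:crit}, every exceptional $y$ lies in infinitely many of these sets. Their limit superior is null for the gauge $(\log1/r)^{-K-2}$.\qed

\begin{remark}\label{rem:sharp}
Let $\mu$ be the normalized Hausdorff measure on the attractor of \eqref{eq:cf}. On its support $|ns-n'|\ge c/n$ for all integers $n\ge1$ and $n'$. Suppose $|y-p_k/q_k|<e^{-q_k^2}$, where $q_{k+1}\ge2q_k$ and $q_1$ is large. Then $|n(s+y)-n'|\ge c/(2q_k^2n)$ for $n\le e^{q_k^2/3}$. Define $\psi(n)=c/(2q_k^2n)$ for $e^{q_{k-1}^2/3}<n\le e^{q_k^2/3}$. This function is decreasing and not summable, yet $W(\psi)$ misses the translated support. By Jarn\'ik's theorem \cite{Jar}, such $y$ form a set of infinite measure for the gauge $(\log1/r)^{-1}$.
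\end{remark}

\section{Conformal Fractals}\label{sec:conf}

In this section we bound $\Ecal(t,l)$ for a Gibbs measure in terms of the frequency of certain coincidences. Fix $\Fcal$ and $\mu$ as in Theorem~\ref{thm:A}.

\subsection{Distortion and diffuseness}
For a word $w$ put $f_w=f_{w_1}\circ\dots\circ f_{w_n}$. We recall some standard facts \cite{Bow,MU}. There is a connected open set $V\supset\Kcal$, relatively compact in $U$ and mapped into itself by each $f_i$, on which
\[
\|Df_w\|\asymp r_w:=\sup_V\|Df_w\|,\qquad\|D^2f_w\|\ll r_w .
\]
Also $r_vr_w\ll r_{vw}\le r_vr_w$ and $e^{-C|w|}\le r_w\le e^{-\kappa|w|}$. The equilibrium state $\PP$ on $\Lambda^\N$ satisfies $d\PP(w\xi)=p_w(\xi)\,d\PP(\xi)$, where $p_w>0$, $p_{vw}(\xi)=p_v(w\xi)p_w(\xi)$, and
\begin{equation}\label{eq:gibbs}
|\log p_w(\xi)-\log p_w(\xi')|\ll e^{-\kappa k}\quad\text{if $\xi,\xi'$ share their first $k\ge0$ letters.}
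\end{equation}
Let $s\in\Kcal$ be the point coded by a $\PP$-random sequence. Let $\Pcal_n$ consist of the cylinders of the minimal words $w$ with $r_w\le e^{-n}$.

\begin{lem}\label{lem:gibbsdiffuse}
Fix $s_0\in\Kcal$. The vector $s$, and the vectors $r_\w^{-1}(f_\w(s)-f_\w(s_0))$ for all words $\w$, are $\Theta$-diffuse for these partitions, with a single $\Theta$.
\end{lem}
\begin{proof}
Only (D3) needs proof. Suppose that $f_w(\Kcal)$ lies within $o(r_w)$ of a hyperplane along some sequence of words. A subsequence of the maps $r_w^{-1}(f_w-f_w(s_0))$ converges in $C^1$, on compact subsets of $V$, to a conformal local diffeomorphism sending $\Kcal$ into a hyperplane. If $d=1$, this makes $\Kcal$ finite. If $d\ge2$, the limit is holomorphic, antiholomorphic or M\"obius, so $\Kcal$ lies in an analytic hypersurface. Both conclusions contradict irreducibility.
\end{proof}

\subsection{Reduction to coincidences}
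Let $\w,\w'$ be independent $\PP$-random words of length $m$, independent of $s$. Say that $(\w,\w',s)$ is a \textbf{$T$-coincidence} if $|\log(r_\w/r_{\w'})|\le1$ and there is $\gamma\in\Gamma$ with $\|\gamma\|\le e^{C_0m}$ such that the $1$-jets of $f_\w$ and $\gamma\circ f_{\w'}$ at $s$ differ by at most $e^{-T}$. Here $C_0$ is a large constant. Let $\Co(m,T)$ be the probability of this event.

\begin{prop}\label{prop:red}
If $C_0$ is large enough and $1\le l\le m\le t/C_0$, then
\[
\Ecal(t,l)\ll t\,\big(e^{-l}+\Co(m,t/10)\big)^\kappa .
\]
\end{prop}
\begin{proof}
We may assume that $l$ is large.

\textbf{Step 1: Linearization.} Let $\phi_\w(s)\in G$ be the matrix, with positive lower right entry, of the affine map $h\mapsto f_\w(s)+Df_\w(s)h$. Put
\[
y_\w(n,s)=a_n\phi_\w(s)^{-1}x_0 .
\]
Let $s\in s(Q)$ with $Q\in\Pcal_n$, and $z=e^n(s-s_Q)$. By Taylor's formula, $\phi_\w(s)^{-1}\phi_\w(s_Q)u(s_Q-s)$ is the map $h\mapsto(I+O(e^{-n}))h+O(e^{-2n})$. Hence, for $0\le j\le n$,
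\begin{equation}\label{eq:lin}
a_{n+j}\phi_\w(s)^{-1}=(I+O(e^{j-n}))\,a_ju(z)\,a_n\phi_\w(s_Q)^{-1}.
\end{equation}
Up to a bounded factor, $y_\w(n,s)$ equals $a_nu\big(r_\w^{-1}(f_\w(s)-f_\w(s_0))\big)x$, where $x=a_{-\log r_\w}u(f_\w(s_0))x_0$ has height at most $e^{Cm}$. By Lemmas~\ref{lem:nd} and~\ref{lem:gibbsdiffuse}, there is $C_1\ge1$ such that
\begin{equation}\label{eq:ndconf}
\PP(\hgt(y_\w(n,s))>H)\ll H^{-\kappa}\qquad(n\ge C_1m,\ H\ge1).
\end{equation}
By \eqref{eq:lin}, the same holds with $s_Q$ in place of $s$.

\textbf{Step 2: Applying Theorem~\ref{thm:C}.} Write a $\PP$-random sequence as $\w\xi$ with $|\w|=m$, and let $s$ be coded by $\xi$. Then $f_\w(s)$ has law $\mu$. By \eqref{eq:gibbs}, the joint law of $(\w,\xi)$ is at most a constant times the product of the marginals.

Put $n=n(\w)=t-l-\lfloor\log(1/r_\w)\rfloor\ge t/2$, and let $Q\in\Pcal_n$ be the cell of $\xi$. The pair $(\w,Q)$ specifies the cell of $\w\xi$ in $\Pcal_{t-l}$. The matrix $a_tu(f_\w(s))\phi_\w(s)a_{-n-l}$ represents the linear map $e^{t-n-l}Df_\w(s)$. It is bounded and varies by $O(e^{-n})$ on $Q$. So \eqref{eq:lin} gives
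\[
a_tu(f_\w(s))x_0=b\,(I+O(e^{l-n}))\,a_lu(z)\,y_\w(n,s_Q),
\]
where $b\in G$ is bounded and depends only on $(\w,Q)$. By \eqref{eq:gibbs}, the law of $\xi$ given $(\w,Q)$ is within $O(e^{-\kappa n})$ in total variation of its law given $Q$ alone. Since $m_X$ is $b$-invariant, convexity gives
\[
\Ecal(t,l)\ll e^{-\kappa t}+\sum_n\EE\big[1_{n(\w)=n}\,\Phi^Q_l(y_\w(n,s_Q))\big],
\]
where $\w$ and $Q$ are now independent. There are $O(t)$ values of $n$.

Fix $n$ and $Q$, apply Corollary~\ref{cor:C} to the law of $y_\w(n,s_Q)$ restricted to $\{n(\w)=n\}$, and average over $Q$. By \eqref{eq:ndconf} and Jensen's inequality, it remains to show that
\begin{equation}\label{eq:close}
n(\w)=n(\w')=n,\qquad\dist\big(y_\w(n,s_Q),y_{\w'}(n,s_Q)\big)\le2e^{-l/2}
\end{equation}
has probability $\ll e^{-\kappa l}+\Co(m,t/10)$.

\textbf{Step 3: Descent.} For $\gamma\in\Gamma$ put $M_\gamma(n,s)=a_n\phi_\w(s)^{-1}\gamma\,\phi_{\w'}(s)a_{-n}$. These are the elements of $G$ that send $y_{\w'}(n,s)$ to $y_\w(n,s)$. On the event \eqref{eq:close}, some $\gamma$ has $\|M_\gamma(n,s)-I\|\ll e^{-l/2}$.

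Put $n_0=n$ and $n_{i+1}=\lceil2n_i/3\rceil$, and stop at the first $i$ with $n_i\le2C_1m$. Let $j=n_i-n_{i+1}$, and now let $Q$ be the cell of $\Pcal_{n_{i+1}}$. By \eqref{eq:lin}, $M_\gamma(n_i,s)$ equals
\[
a_ju(z)\,M_\gamma(n_{i+1},s_Q)\,u(-z)a_{-j}
\]
up to factors $I+O(e^{-n_i/3})$ on both sides. Apply Lemma~\ref{lem:sep} conditionally on $(\w,\w',Q)$; its height condition fails with probability $O(e^{-\kappa j})$, by \eqref{eq:ndconf}. For $\rho\ge e^{-n_i/3}$ we find that, outside an event of probability $O(\rho^\kappa)$, every $\gamma$ satisfies
\[
\|M_\gamma(n_i,s)-I\|\le\rho\quad\Longrightarrow\quad\|M_\gamma(n_{i+1},s)-I\|\le Ce^{-n_{i+1}/2}.
\]
Use this with $\rho\asymp e^{-l/2}$ for $i=0$, and with $\rho=e^{-n_i/3}$ afterwards. The exceptional events have total probability $O(e^{-\kappa l})$. Outside them, the same $\gamma$ satisfies the last bound at every stage.

The final stage has $n_i\le2C_1m$, which gives $\|\gamma\|\le e^{Cm}$ with $C$ independent of $C_0$. At the first stage $n_1\ge t/3$, and the projective map $M_\gamma(n_1,s)$ has the $1$-jet of the identity at $0$ up to $O(e^{-t/6})$. So the $1$-jets of $f_\w$ and $\gamma\circ f_{\w'}$ at $s$ differ by $O(e^{-t/6})$. This is a $t/10$-coincidence.
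\end{proof}

\section{Coincidences Are Rare}\label{sec:coin}

We now complete the proofs of Theorems~\ref{thm:A} and~\ref{thm:D}. The remaining estimate is the following.

\begin{prop}\label{prop:coin}
Suppose $\Fcal$ is not modular. If it consists of M\"obius maps of the line without a common fixed point, then $\Co(m,T)\ll e^{-\kappa m}$ for $T\ge m^C$. Otherwise the same bound holds for $T\ge Cm$.
\end{prop}

Throughout the proof $m$ is large and $T/m$ exceeds a large constant. Put $x=f_{\w'}(s)$, $y=f_\w(s)$ and $\gamma=\left(\begin{smallmatrix}A&b\\c&c_0\end{smallmatrix}\right)$. There are at most $e^{Cm}$ admissible $\gamma$. Given $s$, the point $y$ is within $e^{-\kappa m}$ of a point whose law is $\mu$. So Lemma~\ref{lem:decay}(1) and a union bound give
\begin{equation}\label{eq:small}
\PP(\text{a coincidence occurs with }\|\gamma\|\le H)\ll H^Ce^{-\kappa m}.
\end{equation}

\subsection{Dimension at least two}
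We have $D\gamma(x)=(cx+c_0)^{-1}(A-\gamma(x)c)$, where $c$ is a row vector. At a coincidence, $D\gamma(x)$ is within $e^{Cm-T}$ of the similarity $Df_\w(s)Df_{\w'}(s)^{-1}$, whose ratio is $\asymp1$. So the traceless part $P_\gamma(y)$ of $(A-yc)^*(A-yc)$ has norm at most $e^{Cm-T}$.

The quadratic part of the polynomial $P_\gamma$ is $|y|^2$ times the traceless part of $c^*c$. If $c\ne0$, it has a coefficient $\gg1$, because $c$ is integral and $d\ge2$. The law of $y$ is at most a constant times $\mu$. By Lemma~\ref{lem:decay}(3), these $\gamma$ contribute at most $e^{Cm-\kappa T}$. If $c=0$, then $c_0=\pm1$ and $A,b$ are bounded, so \eqref{eq:small} applies.

\subsection{Dimension one}
Let $\phi=f_\w\circ f_{\w'}^{-1}$, defined near $x$. At a coincidence $|\phi'(x)|\asymp1$, so $|cx+c_0|\asymp1$. The function
\[
F=(cf_{\w'}+c_0)f_\w-(Af_{\w'}+b)
\]
has $C^6$-norm at most $e^{Cm}$ on $V$, and $|F(s)|\ll e^{-T}$. Apply Lemma~\ref{lem:decay}(2) successively to the normalized functions $F,F',F'',F'''$, and sum over $\gamma$. After discarding an event of probability $O(e^{-\kappa T})$, we may assume that
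\begin{equation}\label{eq:jets}
\text{the $4$-jets of $\phi$ and $\gamma$ at $x$ differ by }O(e^{-\kappa T}).
\end{equation}
From $\gamma''=\pm2c(cx+c_0)^{-3}$ and $A-c\gamma(x)=\pm(cx+c_0)^{-1}$ we then get
\begin{equation}\label{eq:gam}
\|\gamma\|\ll1+|\phi''(x)|.
\end{equation}

Let $Sf=f'''/f'-\frac32(f''/f')^2$ be the Schwarzian derivative. It vanishes exactly for M\"obius maps, and $S(f\circ g)=(Sf\circ g)g'^2+Sg$. By \eqref{eq:jets}, $S\phi(x)$, $(S\phi)'(x)$ and $Sf_\w(s)-Sf_{\w'}(s)$ are $O(e^{-\kappa T})$. For a left-infinite word $\xi$, the functions $Sf_w$ converge as $w$ runs through the suffixes of $\xi$. The convergence is uniform on a complex neighbourhood of $\overline V$, so the limit $S_\xi$ is analytic. (This is the dual system of \cite{BKT}, with the Schwarzian in place of $f''/f'$.)

\textbf{Case 1: the $S_\xi$ are not all equal.} As $\Kcal$ is infinite, two of them differ at a point of $\Kcal$. Take long suffixes $v_0,v_0'$ of equal length of the two words, and a long prefix $v_1$ of a coding of that point. Then $v=v_0v_1$ and $v'=v_0'v_1$ satisfy $|Sf_{\sigma v}-Sf_{\sigma'v'}|\gg1$ on $\Kcal$, for all words $\sigma,\sigma'$. For $|w|\le m$ it follows that
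\[
|Sf_{\sigma vw}(s)-Sf_{\sigma'v'w}(s)|\gg r_w^2\ge e^{-Cm}.
\]
Fix $\w'$ and $s$, and reveal $\w$ from right to left in blocks of length $|v|$. At each stage, at least one of the blocks $v,v'$ is incompatible with $Sf_\w(s)=Sf_{\w'}(s)+O(e^{-\kappa T})$. Each block has conditional probability $\gg1$. So the probability of a coincidence is $O(e^{-\kappa m})$.

\textbf{Case 2: all $S_\xi$ equal one function $q\not\equiv0$.} Then $Sf_w=q-(q\circ f_w)f_w'^2$ for all $w$, and so $S\phi=q-(q\circ\phi)\phi'^2$. Differentiating at $x$ gives $|q(y)\phi''(x)|\ll1$. Since $q$ has finitely many zeros on $\overline V$, we have $|q(y)|\ge e^{-\e m}$ outside an event of probability $O(e^{-\kappa\e m})$. Now use \eqref{eq:gam} and \eqref{eq:small}, with $\e$ small.

\textbf{Case 3: all $S_\xi$ vanish.} The formula of Case 2 shows that every $f_i$ is M\"obius. Suppose they have a common fixed point $\zeta\in\R\cup\{\infty\}$. It lies outside $U$, since $\Kcal$ is not a point. As $\phi$ fixes $\zeta$,
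\[
\frac{\phi''(x)}{2\phi'(x)}=\frac1{\zeta-x}-\frac{\phi'(x)}{\zeta-y}=O(1),
\]
and \eqref{eq:gam} and \eqref{eq:small} apply.

Suppose finally that there is no common fixed point. Let $g_w\in G$ be the matrix of $f_w$. A M\"obius map is determined by its $2$-jet, so \eqref{eq:jets} gives $\|g_\w-\gamma g_{\w'}\|\ll e^{-\kappa T}$, after changing the sign of $\gamma$ if necessary. Proposition~\ref{prop:mob} below finishes the proof of Proposition~\ref{prop:coin}.\qed

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:D}}
Let $\Fcal$ be non-modular. Propositions~\ref{prop:red} and~\ref{prop:coin}, with $m=l$, give $\Ecal(t,l)\ll te^{-\kappa l}$ for $l\le t/C$. In the M\"obius case without a common fixed point, they give it for $l\le(t/10)^{1/C}$. The largest permitted $l$ yields Theorem~\ref{thm:D}. The choice $l=\lceil K\log t\rceil$, with $K$ large, and Proposition~\ref{prop:crit} yield Theorem~\ref{thm:A}(1).

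If $\Fcal$ is modular, the $g_i$ generate a group with a finite orbit through some $hx_0\in X$. Given $s\in\Kcal$ and $t$, write $s=f_w(s')$ with $s'\in\Kcal$ and $r_w\asymp e^{-t}$. The M\"obius map $a_tu(s)g_w$ has bounded $2$-jet at $s'$ and derivative $\asymp1$ there, so it is a bounded element of $G$. Hence $a_tu(s)hx_0=(a_tu(s)g_w)g_w^{-1}hx_0$ stays in a compact set. By Dani's correspondence \cite{Dan}, $h^{-1}(s)$ is badly approximable. So $h^{-1}(\Kcal)$ misses $W(\psi)$ for $\psi(q)=1/(q\log(q+1))$.\qed

\appendix
\section{M\"obius Systems on the Line}\label{sec:mob}

Here $\Fcal$ is a non-modular M\"obius system without a common fixed point, and $\Gamma_\Fcal$ is the group generated by the matrices $g_i$. Each $f_w$ has an attracting fixed point, so $\Gamma_\Fcal$ preserves no point or pair of points of the complex projective line. It is therefore Zariski dense in $\PGL_2$.

\begin{prop}\label{prop:mob}
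There is $C_2$ such that, for large $m$ and every word $\w'$ of length $m$, the following set has probability $O(e^{-\kappa m})$: the set of words $\w$ of length $m$ with $\|g_\w-\gamma_\w g_{\w'}\|\le\exp(-m^{C_2})$ for some $\gamma_\w\in\Gamma$ of norm at most $e^{C_0m}$.
\end{prop}

We will perturb $(g_i)$ to make these relations exact, so we need a spectral gap that is uniform under perturbation. The use of the product formula below is modelled on Breuillard's height gap theorem \cite{Bre}.

\begin{lem}\label{lem:gap}
There are $\e>0$ and a neighbourhood $\mathcal B$ of $(g_i)$ in $G^\Lambda$ such that $\max_i\|\tilde g_i\nu-\nu\|_{\mathrm{TV}}\ge\e$ for all $(\tilde g_i)\in\mathcal B$ and all countably supported probability measures $\nu$ on $X$.
\end{lem}
\begin{proof}
Suppose not. Take a sequence of tuples $\tilde g\to g$ and measures $\nu$ with $\max_i\|\tilde g_i\nu-\nu\|_{\mathrm{TV}}\le\e\to0$. Any fixed group word in the $\tilde g_i$ then moves $\nu$ by $O(\e)$.

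\textbf{Step 1: Rationality.} Fix two elements of $\Gamma_\Fcal$ that generate a Schottky group. By ping-pong, their perturbations eventually generate a free subgroup $F_2$ of $\PGL_2(\R)$. Call two lattices commensurable if their $\Q$-spans are homothetic.

If $x,x'$ are not commensurable, their common stabilizer in $F_2$ is cyclic. Otherwise it is not solvable, so its matrices span $\mathrm M_2(\R)$. Then $\mathrm{End}(\Q x)=\mathrm{End}(\Q x')$, and $\Q x,\Q x'$ are homothetic by the Skolem--Noether theorem.

For an action of $F_2$ with cyclic stabilizers, the representation on $\ell^2$ is weakly contained in the regular one. So some generator moves any finite measure by an absolute proportion of its mass. Applied to $\nu\otimes\nu$ on the non-commensurable pairs, this shows that they have mass $O(\e)$. Thus one commensurability class has $\nu$-mass $1-O(\e)$, and it must be invariant under each $\tilde g_i$.

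Restrict $\nu$ to this class and conjugate. We may then regard the $\tilde g_i$ as elements of $\PGL_2(\Q)$, and $\nu$ as an $O(\e)$-invariant probability measure on $\PGL_2(\Q)/\PGL_2(\Z)$. It projects to such a measure on the Bruhat--Tits tree $\mathcal T_p$ of each prime $p$.

\textbf{Step 2: Integrality.} Put $\varrho(g)=(\tr g)^2/\det g$. The translation length of $g$ on $\mathcal T_p$ is $\max(0,\log_p|\varrho(g)|_p)$. Let $\ell_p$ be the largest translation length of the $\tilde g_w$ with $|w|\in\{1,2\}$.

The subtrees on which $\tilde g_i$ has displacement at most $\ell_p$ meet pairwise, since otherwise some $\tilde g_i\tilde g_j$ would translate by more than $\ell_p$. By Helly's property they have a common point. So a group word of length $n$ has translation length at most $n\ell_p$.

For each $w$ of length $1$ or $2$, fix a conjugate $g_w'$ of $g_w$ in $\Gamma_\Fcal$ that shares no fixed point with $g_w$. Put $\sigma_w=\tr[\tilde g_w,\tilde g_w']-2$. Eventually this is a nonzero rational number with $|\sigma_w|\ll1$, and $|\sigma_w|_p\le p^{C\ell_p}$ for all $p$.

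Suppose that $\tilde g_w$ has translation length $\ell_p>0$. By almost invariance, the vertices whose projection to its axis lies in a given segment $I$ have mass $O(\e(1+|I|/\ell_p))$. The same holds for $\tilde g'_w$. If the two axes were disjoint, every vertex would project to the foot of the bridge on at least one of them, which is impossible for small $\e$. So they meet in a segment $I$. Every vertex projects into $I$ on at least one axis, whence $|I|\gg\ell_p/\e$.

Diagonalize $\tilde g_w$ over $\Q_p$, and write $\tilde g_w'=k\tilde g_wk^{-1}$ with $k=(k_{ij})$. A direct computation gives
\[
\sigma_w=(\varrho(\tilde g_w)-4)^2\,\frac{k_{11}k_{22}}{\det k}\,\frac{k_{12}k_{21}}{\det k}.
\]
The two fractions differ by $1$, and the valuation of their ratio is $\pm|I|$. Hence $|\sigma_w|_p=p^{2\ell_p-|I|}$. The product formula for $\prod_w\sigma_w$ now gives
\[
0\le C-(\kappa/\e-C)\sum_p\ell_p\log p .
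\]
The $\ell_p$ are integers, so they all vanish once $\e$ is small.

\textbf{Step 3: Conclusion.} The group generated by the $\tilde g_i$ fixes a point in every $\mathcal T_p$, and it fixes the standard vertex for all but finitely many $p$. So it has a finite orbit on $X$, and $\varrho$ is an integer on all its elements. By discreteness, each fixed group word eventually has the same trace in $\tilde g$ as in $g$. Finitely many traces determine an absolutely irreducible tuple up to conjugacy. So $\tilde g$ is eventually conjugate to $g$. Then $\Gamma_\Fcal$ has a finite orbit on $X$, which means that $\Fcal$ is modular. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:exact}
Uniformly in $(\tilde g_i)\in\mathcal B$ and $x\in X$, a random word $\w$ of length $m$ satisfies $\PP(\tilde g_\w x=x_0)\ll e^{-\kappa m}$.
\end{lem}
\begin{proof}
Let $G$ act on $\ell^2(X)$, with counting measure, and fix an integer $K>8/\e$. No unit vector $F$ satisfies $\|\tilde g_vF-\tilde g_{v'}F\|\le\e/8$ for all $v,v'\in\Lambda^K$. Indeed, fixing a letter $1\in\Lambda$, we would have $\|\tilde g_i\tilde g_1^kF-\tilde g_1^{k+1}F\|\le\e/8$ for $0\le k<K$. The measure $K^{-1}\sum_{k<K}|\tilde g_1^kF|^2$ would then contradict Lemma~\ref{lem:gap}. So any average of the operators $\tilde g_v$, $v\in\Lambda^K$, with weights bounded below has norm at most $1-c$, where $c>0$ depends only on $\e$ and that lower bound.

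Write $\w=v_1w_1\cdots v_kw_kw$ with $|v_j|=K$, $|w_j|=R$ and $|w|<K+R$. Condition on $w$ and the $w_j$. Factor $p_\w$ along the blocks $w_{j-1}v_j$ and use \eqref{eq:gibbs}. The conditional law of $(v_1,\dots,v_k)$ is then at most $\exp(Cke^{-\kappa R})$ times a product measure, whose weights are bounded below independently of $R$. Under the product measure, the probability of $\tilde g_\w x=x_0$ is a matrix coefficient of a product of $k$ such averages and of unitary operators. Hence
\[
\PP(\tilde g_\w x=x_0)\le\exp(Cke^{-\kappa R})(1-c)^k .
\]
Fix $R$ large to conclude.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mob}]
Let $\mathcal A$ be the set of words in question. Consider the polynomial
\[
P(\tilde g)=\sum_{\w\in\mathcal A}\|\tilde g_\w-\gamma_\w\tilde g_{\w'}\|^2+\sum_i(\det\tilde g_i-\det g_i)^2
\]
in the $4|\Lambda|$ entries of $\tilde g$, where the norm is Euclidean. It has degree $O(m)$ and integer coefficients of size at most $e^{Cm}$. Also $P(g)\le e^{Cm}\exp(-2m^{C_2})$.

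Fix a closed rational box around $g$ whose intersection with $G^\Lambda$ lies in $\mathcal B$. We use the following consequence of \cite[Theorem 1]{JPT}. On a fixed rational box in $\R^n$, the minimum of an integer polynomial of degree at most $k\ge2$, with coefficients at most $H\ge2$, is either zero or at least $\exp(-Ck^{n+1}\log H)$ in modulus. So if $C_2$ is large, $P$ vanishes at some $\tilde g\in\mathcal B$. Every $\w\in\mathcal A$ then satisfies $\tilde g_\w(\tilde g_{\w'}^{-1}x_0)=x_0$, and Lemma~\ref{lem:exact} applies.
\end{proof}

\end{document}
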